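\documentclass[a4paper,12pt]{amsart}
\usepackage{microtype,mathtools,amssymb,a4wide,hyperref}
\usepackage[utf8]{inputenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetry breaking in the Fourier concentration problem]{Symmetry breaking in the concentration problem for the Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Faber--Krahn inequality for the Fourier transform, which is the form of the Donoho--Stark conjecture in which both sets are free, is false in high dimensions. For large measure, neither two balls nor any other pair of rotation invariant sets maximizes the concentration. A small modification of the sets reduces the energy that escapes by a power of their measure.
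\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Given a set $\Sigma\subset\R^d$ of finite measure, let $PW_\Sigma$ be the Paley--Wiener space of those $f\in L^2(\R^d)$ whose Fourier transform
\[
\hat f(\xi)=\int_{\R^d}f(x)e(-x\cdot\xi)\,dx,\qquad e(t)\coloneqq e^{2\pi i t},
\]
vanishes outside $\Sigma$. The largest fraction of its energy that such a function can place on a second set $\Omega\subset\R^d$ is
\[
\mathcal C(\Omega,\Sigma)\coloneqq\sup_{f\in PW_\Sigma\setminus\{0\}}\frac{\int_\Omega|f(x)|^2\,dx}{\int_{\R^d}|f(x)|^2\,dx}.
\]
Donoho and Stark \cite{DS89} conjectured that, if $d=1$ and $\Sigma$ is an interval, then intervals maximize $\mathcal C(\cdot,\Sigma)$ among sets of given measure. They verified this for small sets in \cite{DS93}. The full conjecture has recently been proved by Abreu and Speckbacher \cite{AS26}, and its stability by Zelent \cite{Zel26}.

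The two sets play the same role in $\mathcal C(\Omega,\Sigma)$, so it is natural to let both of them vary. The expected answer, in any dimension, is the Faber--Krahn inequality
\begin{equation}\label{eq:FK}
\mathcal C(\Omega,\Sigma)\le \mathcal C(\Omega^*,\Sigma^*),
\end{equation}
where $\Omega^*$ and $\Sigma^*$ are the balls centered at the origin with the measures of $\Omega$ and $\Sigma$. The extremal functions would then be the generalized prolate spheroidal functions of Slepian \cite{Sle64}.

The neighboring problems that have been solved all point to \eqref{eq:FK}. Balls are optimal in the Fock space in every dimension \cite{NT22}, and discs are optimal for complex polynomials on the sphere \cite{KNOT22,Fra23}. Both facts are stable, as shown by G\'omez, Guerra, Ramos and Tilli \cite{GGRT24} and by Garc\'ia-Ferrero and Ortega-Cerd\`a \cite{GO25}, respectively. In the latter work the polynomial problem is introduced as a finite-dimensional model of the one of Donoho and Stark.

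For large sets the concentration can be extremely close to $1$, and it is better to look at the \emph{leakage}
\[
L(\Omega,\Sigma)\coloneqq 1-\mathcal C(\Omega,\Sigma).
\]
It is positive for all sets of finite measure by the theorem of Amrein--Berthier and Benedicks \cite{AB77,Ben85}. Explicit lower bounds are due to Nazarov \cite{Naz93} for $d=1$ and to Jaming \cite{Jam07} in general. Here too balls are thought to be the extreme case, and this is how the optimal order $\exp(-C(|\Omega||\Sigma|)^{1/d})$ is predicted in the introduction of \cite{Jam07}.

Our aim is to show that \eqref{eq:FK} is false in high dimensions. We say that a set is \emph{radial} if it is measurable and invariant under the orthogonal group. Since $L(t\Omega,t^{-1}\Sigma)=L(\Omega,\Sigma)$, there is no loss of generality in giving both sets the same measure.

\begin{thm}\label{thm:main}
For every $A>0$ there exists $d_0$ such that, for every $d\ge d_0$ and every $s\ge s_0(d,A)$, the following holds. If $\Omega,\Sigma\subset\R^d$ are radial sets with $|\Omega|=|\Sigma|=s$, then there are measurable sets $\Omega',\Sigma'$ with
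\[
|\Omega'|=|\Sigma'|=s,\qquad |\Omega'\triangle\Omega|+|\Sigma'\triangle\Sigma|\le s^{1-1/d},
\]
such that
\[
L(\Omega',\Sigma')\le s^{-A}L(\Omega,\Sigma).
\]
In particular, no pair of radial sets maximizes the concentration among pairs of sets of measure $s$, and \eqref{eq:FK} fails.
\end{thm}

The failure cannot be repaired by inserting a constant, or by restricting the attention to sets of small Fraenkel asymmetry. We state this in the language of the uncertainty principle. Let $K(\Omega,\Sigma)$ be the best constant in
\[
\|f\|_2^2\le K(\Omega,\Sigma)\left(\int_{\R^d\setminus\Omega}|f|^2+\int_{\R^d\setminus\Sigma}|\hat f|^2\right),\qquad f\in L^2(\R^d).
\]

\begin{cor}\label{cor:UP}
Let $A$, $d$ and $s$ be as in Theorem~\ref{thm:main}, and let $B$ be the ball of measure $s$ centered at the origin. There are sets $\Omega',\Sigma'$ of measure $s$ such that
\[
\frac{|\Omega'\triangle B|+|\Sigma'\triangle B|}{|B|}\le s^{-1/d}
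\qquad\text{and}\qquad
K(\Omega',\Sigma')\ge \frac{s^{A}}2\,K(B,B).
\]
\end{cor}

The idea of the proof is the following. For radial sets, the part of an extremal function that leaks out of $\Omega$ inherits a large symmetry. After smoothing and localizing, it is a superposition of modulated \emph{chirps} $e(\tau|x|^2)$ in $d-1$ of the variables, and the number of these chirps is a power of the radius whose exponent does not depend on $d$. We split each chirp into a piece with small support and a piece with small spectrum. Adding these supports to $\Omega$ and these spectra to $\Sigma$ absorbs most of the leakage. The saving in measure is a power whose exponent is proportional to $d$, and in high dimensions it outweighs all the other costs. The splitting is provided by the next result, a correction theorem of Menshov type with polynomial bounds.

\begin{thm}\label{thm:chirp}
For all $\delta,A>0$ there exist $c>0$ and $X_0$ such that, for every $m\ge1$ and every $X\ge X_0$, there are a set $E\subset[-X,X]^m$ and an exponential sum $G(x)=\sum_{k=1}^J a_ke(\lambda_k\cdot x)$, $\lambda_k\in\R^m$, with
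\[
|E|\le X^{(1-c)m},\qquad J\le X^{\delta m},\qquad \sum_{k=1}^J|a_k|\le X^{\delta m},
\]
and
\[
\bigl|e(|x|^2)-G(x)\bigr|\le X^{-Am}\qquad\text{for all } x\in[-X,X]^m\setminus E.
\]
\end{thm}

Notice that the local frequencies of the chirp fill a cube of side comparable to $X$, so that its Fourier series on $[-X,X]^m$ has about $X^{2m}$ significant terms. It is essential for us that $c$ does not depend on $m$.

The mechanism behind Theorem~\ref{thm:chirp} comes from the theory of matrix rigidity. Alman and Williams \cite{AW17} showed that the Walsh--Hadamard matrix is not rigid by replacing a function of a concentrated sum with a polynomial of low degree, and we borrow this idea from them. Dvir and Liu \cite{DL20} extended their result to Fourier and circulant matrices, by modifying a few values of a finite chirp so that most of its Fourier coefficients vanish. The closest result that we know is due to Malykhin \cite{Mal26}, who approximates the discrete Fourier matrix of any order $N$, in an $\ell^1$ sense, by a matrix of rank $N^{1-a}$, through a comparison with a Kronecker power. Theorem~\ref{thm:chirp} is a continuous counterpart of these results, and we give a direct proof of it. A different use of sparse sets in the uncertainty principle can be found in \cite{NO17}. We are not aware of any earlier application of non-rigidity to shape optimization.

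The paper is structured in the following way. In Section~\ref{sec:chirps} we prove some lemmas on the binary expansion of a quadratic phase and deduce Theorem~\ref{thm:chirp}. In Section~\ref{sec:axial} we decompose functions with axial symmetry. Section~\ref{sec:proofs} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:UP}. In Section~\ref{sec:remarks} we point out the questions that our results do not settle.

\section{On the correction of chirps}
\label{sec:chirps}

Given integers $m,n\ge1$, we set $N=2nm$ and label the coordinates of $t\in\R^N$ as $t_{i,j}$, with $1\le i\le m$ and $-n\le j\le n-1$. We introduce the following notation:
\begin{align*}
\theta(x)&=(2^jx_i)_{i,j}\in\R^N,\qquad x\in\R^m,\\
Y(t)&=\sum_{i=1}^m\Bigl(t_{i,0}^2+2\sum_{j=0}^{n-1}t_{i,j}\,(2t_{i,-j-1}-t_{i,-j})\Bigr).
\end{align*}
After collecting terms, $Y=\sum_{\nu=1}^NY_\nu$, where the $Y_\nu$ are the monomials $-t_{i,0}^2$, $4t_{i,j}t_{i,-j-1}$ for $0\le j<n$, and $-2t_{i,j}t_{i,-j}$ for $1\le j<n$. Each variable appears in at most two of them.

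The first lemma says that $|x|^2$ can be recovered modulo $1$ from $\theta(x)$ modulo $\Z^N$.

\begin{lemma}\label{lem:digits}
Let $x\in\R^m$ and $t\in\theta(x)+\Z^N$, and assume that $t_{i,-n}=2^{-n}x_i$ for all $i$. Then $Y(t)-|x|^2\in\Z$.
\end{lemma}

\begin{proof}
It is enough to consider $m=1$. Let $k_j=2^jx-t_j\in\Z$, so that $k_{-n}=0$, and let
\[
b_j=k_{-j}-2k_{-j-1}=2t_{-j-1}-t_{-j},\qquad 0\le j<n.
\]
The $b_j$ are integers and $k_0=\sum_{j}2^jb_j$. Hence, modulo $1$,
\[
x^2=t_0^2+2xk_0-k_0^2\equiv t_0^2+2\sum_{j=0}^{n-1}(2^jx)b_j\equiv t_0^2+2\sum_{j=0}^{n-1}t_jb_j=Y(t).\qedhere
\]
\end{proof}

In what follows, probabilities and expectations refer to a point $x$ uniformly distributed in $[-2^{n-1},2^{n-1})^m$. Every coordinate of $\theta(x)$ is then uniformly distributed modulo $1$.

\begin{lemma}\label{lem:concentration}
Let $F:\R^N\to\R$ be $\Z^N$-periodic and $\Lambda$-Lipschitz in each variable. Then, for every $\tau>0$,
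\[
\mathbb P\bigl(|F(\theta(x))-\mathbb E F(\theta(x))|>\tau N\bigr)\le 2\exp(-\tau^2N/\Lambda^2).
\]
\end{lemma}

\begin{proof}
We write $2^{-n}x_i\equiv\sum_{l\ge1}\beta_{i,l}2^{-l}$ modulo $1$, with independent binary digits $\beta_{i,l}$. Then
\[
2^jx_i\equiv\sum_{l>n+j}\beta_{i,l}2^{n+j-l}.
\]
Changing one digit moves these representatives by amounts whose sum over $j$ is at most $1$. The same is true if, for a fixed $i$, we change all the digits with $l>2n$ at once, because $\sum_{j<n}2^{j-n}\le1$. Thus $F(\theta(x))$ is a function of $k=(2n+1)m\le 2N$ independent random variables, and it changes by at most $\Lambda$ when one of them is changed. By McDiarmid's inequality \cite{McD89}, such a function deviates from its mean by more than $u$ with probability at most $2\exp(-2u^2/(k\Lambda^2))$.
\end{proof}

Choosing a representative modulo $1$ is a discontinuous operation, and we replace it by a smooth average. Fix a smooth probability density $\phi$ supported in $(-1,1)$. For $0<\eta\le\frac1{20}$ let
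\[
\kappa=\mathbf 1_{[-1/2,1/2]}*\eta^{-1}\phi(\cdot/\eta),\qquad\text{so that}\quad\sum_{k\in\Z}\kappa(\cdot+k)=1.
\]
Given a function $H$ on $\R^N$, we define the $\Z^N$-periodic function
\[
\mathcal MH(\theta)=\sum_{t\in\theta+\Z^N}H(t)\prod_{i,j}\kappa(t_{i,j}).
\]
This is a convex combination of values of $H$. We call the points $t$ with nonzero weight the \emph{lifts} of $\theta$, and we note that they lie in $[-1,1]^N$. A coordinate of $\theta$ is \emph{ambiguous} if its distance to $\frac12+\Z$ is less than $\eta$. In any other coordinate, all the lifts agree and belong to $[-\frac12+\eta,\frac12-\eta]$.

The function $\psi(u)=\sum_k(u+k)\kappa(u+k)$ is $1$-periodic and satisfies $|\psi|\le1$, $|\psi^{(l)}|\le C_l\eta^{-l}$, and $\psi(u)=u$ for $|u|\le\frac12-\eta$. Applying $\psi$ to each coordinate, we set
\begin{gather*}
Z_\nu(t)=Y_\nu(\psi(t)),\qquad Z=\sum_{\nu=1}^NZ_\nu,\qquad \mu=\mathbb E\,Z(\theta(x)),\\
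h_\nu=2\pi i\,(Z_\nu-\mu/N),\qquad g_\nu=e(Y_\nu-Z_\nu)-1.
\end{gather*}
Since $|\mu|\le4N$, each of the functions $h_\nu$, $g_\nu$ has derivatives of order $l\ge 0$ bounded by $C_l\eta^{-l}$ on $[-2,2]^N$, with $C_l$ independent of $\eta,m,n$. Each of them depends on at most two variables.

For $0<p\le1$ and a $\Z^N$-periodic function $F$ we write $[F]_p=\sum_{k\in\Z^N}|\hat F(k)|^p$. This quantity is subadditive and submultiplicative.

\begin{lemma}\label{lem:sparse}
For every $p\in(0,1]$ there is a constant $C_p\ge1$, independent of $\eta,m,n$, such that every product $H$ of $l$ of the functions $h_\nu,g_\nu$, with repetitions allowed, satisfies
\[
[\mathcal MH]_p\le (C_p\eta^{-4})^l.
\]
\end{lemma}

\begin{proof}
We regard a factor as a function of two variables, multiply it by a fixed cutoff which equals $1$ on $[-1,1]^2$ and is supported in $(-2,2)^2$, and expand it in a Fourier series of period $4$. The coefficient of index $k\in\Z^2$ is bounded by $C_M(1+\eta|k|)^{-M}$ for every $M$, so the sum of the $p$-th powers of the moduli of the coefficients is at most $C\eta^{-2}$, with $C=C(p)$. Multiplying the $l$ series, we obtain
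\[
H(t)=\sum_\omega c_\omega e(\omega\cdot t)\quad\text{on }[-1,1]^N,\qquad \sum_\omega|c_\omega|^p\le (C\eta^{-2})^l,
\]
where each $\omega\in\R^N$ has at most $2l$ nonzero coordinates. By the Poisson summation formula,
\[
\mathcal M[e(\omega\cdot t)](\theta)=\prod_{i,j}\sum_{k\in\Z}\hat\kappa(k-\omega_{i,j})e(k\theta_{i,j}).
\]
A factor with $\omega_{i,j}=0$ is identically $1$. Since $|\hat\kappa(u)|\le|\hat\phi(\eta u)|$, any other factor has $[\,\cdot\,]_p\le C\eta^{-1}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chirp}]
We proceed in four steps.

\noindent\textit{Step 1: The parameters and a generating function.}
We may assume $A\ge1$. Let $\delta'=\delta/4$. We choose successively $p\in(0,\frac12)$, $\eta\in(0,\frac1{20}]$ and $T\ge2$ such that
\begin{equation}\label{eq:parameters}
\frac1p=2+\frac A{\delta'},\qquad
3\eta+20\eta\log(C_p\eta^{-5})\le p\delta'\log2,\qquad
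2e^{2\pi}\Bigl(\frac3T\Bigr)^{10\eta}\le2^{-A}.
\end{equation}
They depend only on $\delta$ and $A$. Given $X\ge64$, let $n$ be the integer with $4X\le2^n<8X$. Then
\begin{equation}\label{eq:NX}
X^{2m}\le2^N\le X^{3m}.
\end{equation}
For $z\in\C$ we define
\[
\mathcal G(z,\theta)=e(\mu)\,\mathcal M\Bigl[e\bigl(z(Z-\mu)\bigr)\prod_{\nu=1}^N(1+zg_\nu)\Bigr](\theta)=\sum_{l\ge0}\mathcal G_l(\theta)z^l,
\]
which is entire in $z$. Notice that $\mathcal G(1,\cdot)=\mathcal M[e(Y)]$. If $x\in[-X,X]^m$, then $|2^{-n}x_i|\le\frac14$, so all the lifts of $\theta(x)$ satisfy the hypothesis of Lemma~\ref{lem:digits}. Therefore
\begin{equation}\label{eq:G1}
\mathcal G(1,\theta(x))=e(|x|^2),\qquad x\in[-X,X]^m.
\end{equation}

\noindent\textit{Step 2: The exceptional set.}
Let $E$ be the set of $x\in[-X,X]^m$ for which $|Z(\theta(x))-\mu|>N/T$ or $\theta(x)$ has more than $5\eta N$ ambiguous coordinates.

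The function $Z$ is $C\eta^{-1}$-Lipschitz in each variable. The number of ambiguous coordinates is at most $\sum_{i,j}\sigma(\theta_{i,j})$, where $\sigma$ is the periodic trapezoid that equals $1$ within distance $\eta$ of $\frac12+\Z$ and vanishes beyond distance $2\eta$. It is $\eta^{-1}$-Lipschitz and has mean $3\eta$. Two applications of Lemma~\ref{lem:concentration} give $c=c(\eta,T)>0$ such that $\mathbb P(E)\le4\cdot2^{-cN}$. By \eqref{eq:NX},
\[
|E|\le4(8X)^mX^{-2cm}\le X^{(1-c)m},
\]
provided $X^c\ge32$.

\noindent\textit{Step 3: Truncation of the power series.}
Let $x\in[-X,X]^m\setminus E$ and let $t$ be a lift of $\theta(x)$. We have $g_\nu(t)=0$ unless $Y_\nu$ involves an ambiguous coordinate. Hence at most $10\eta N$ of the numbers $g_\nu(t)$ are nonzero, and all of them have modulus at most $2$. Moreover, $Z(t)=Z(\theta(x))$. Thus
\[
|\mathcal G(z,\theta(x))|\le e^{2\pi N}(3T)^{10\eta N}\qquad\text{for }|z|=T.
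\]
Let $D=\lfloor20\eta N\rfloor$ and $F=\sum_{l\le D}\mathcal G_l$. By \eqref{eq:G1}, Cauchy's estimates and \eqref{eq:parameters},
\begin{equation}\label{eq:taylor}
\bigl|e(|x|^2)-F(\theta(x))\bigr|\le 2e^{2\pi N}(3T)^{10\eta N}T^{-20\eta N}\le2^{-AN}.
\end{equation}

\noindent\textit{Step 4: Truncation of the Fourier series.}
We expand $e(z(Z-\mu))=\prod_\nu\exp(zh_\nu)$ in powers of $z$. This shows that $F$ is a linear combination, with coefficients of modulus at most $1$, of the functions $\mathcal MH$, where $H$ runs over the monomials of degree at most $D$ in the $2N$ functions $h_\nu,g_\nu$. Since $D\le N$, the number of these monomials is at most
\[
\binom{3N}{D}\le\eta^{-D}(1+\eta)^{3N}\le\eta^{-D}e^{3\eta N}.
\]
By Lemma~\ref{lem:sparse} and \eqref{eq:parameters},
\[
[F]_p\le e^{3\eta N}(C_p\eta^{-5})^{20\eta N}\le2^{p\delta'N}.
\]
Consequently $\sum_k|\hat F(k)|\le2^{\delta'N}$, and the $j$-th largest Fourier coefficient of $F$ has modulus at most $2^{\delta'N}j^{-1/p}$. Let $F_0$ be the sum of the $J=\lceil2^{\delta'N}\rceil$ largest terms. Then
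\[
\|F-F_0\|_\infty\le2^{\delta'N}J^{1-1/p}\le2^{\delta'N(2-1/p)}=2^{-AN}.
\]
Since $\theta$ is linear, $G=F_0\circ\theta$ is an exponential sum with at most $J$ terms. By \eqref{eq:NX} and \eqref{eq:taylor}, $J\le2X^{3\delta m/4}$, the sum of the moduli of the coefficients is at most $X^{3\delta m/4}$, and the error outside $E$ is at most $2X^{-2Am}$. The theorem follows if $X_0=X_0(\delta,A)$ is large enough.
\end{proof}

\section{Functions with axial symmetry}
\label{sec:axial}

We write $x=(x_1,x')\in\R\times\R^{d-1}$, and we say that a function is \emph{axial} if it depends only on $x_1$ and $|x'|$. We denote by $B_T$ the open ball of radius $T$ centered at the origin. From now on $\varphi\in C_c^\infty(B_1)$ is a fixed radial probability density, $R$ is a large parameter, and the constants $C$ may depend on $d$ and $A$, but not on $R$.

\begin{prop}\label{prop:axial}
For every $A>0$ there exists $d_0\ge100$ with the following property. For every $d\ge d_0$ there is an integer $k_0$ such that, for all large $R$, there are sets $E,F\subset\R^d$ with
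\[
|E|\le R^{d-15},\qquad|F|\le1,
\]
for which the following holds. Every axial function $u\in C^\infty(\R^d)$ that vanishes outside $B_{8R}$ and satisfies
\begin{equation}\label{eq:sobolev}
\|\partial^\gamma u\|_2\le R^{16|\gamma|},\qquad|\gamma|\le k_0,
\end{equation}
can be written as $u=u_1+u_2+u_3$, where $u_1$ vanishes outside $E$, $u_2\in PW_F$, and
\[
\|u_1\|_2+\|u_2\|_2\le R^{19d},\qquad\|u_3\|_2\le R^{-Ad}.
\]
\end{prop}

\begin{proof}
Let $c$ be the constant of Theorem~\ref{thm:chirp} for the parameters $\delta=\frac1{44}$ and $2(A+20)$. We choose $d_0\ge100$ with $c(d_0-1)\ge37$. For $d\ge d_0$ we set
\[
m=d-1,\qquad k=\lceil(A+20)d\rceil,\qquad k_0=k+d,\qquad X=R^{1+1/d},\qquad \mathcal Q=[-X,X]^d.
\]

\noindent\textit{Step 1: Expansion in chirps.}
Let $w(x)=\hat\varphi(x/(100R))$. It is a radial function in $PW_{B_{1/R}}$, with $|w|\le1$ everywhere and $w\ge\frac12$ on $B_{8R}$. Let $\zeta\in C^\infty(\R)$ vanish on $(-\infty,1]$ and equal $1$ on $[4,\infty)$. We define
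\[
U(t,y)=\zeta(y)\,\frac uw\bigl(t,\sqrt y,0,\dots,0\bigr)\quad\text{for }y\ge1,\qquad U(t,y)=0\quad\text{for }y<1,
\]
where $u/w$ is understood to be $0$ outside $B_{8R}$. Then
\begin{equation}\label{eq:uU}
u(x)=w(x)\,U(x_1,|x'|^2)\qquad\text{if }|x'|\ge2.
\end{equation}
By \eqref{eq:sobolev} and the Sobolev embedding, $|\partial^\gamma U|\le CR^{16(|\gamma|+d)}$ for $|\gamma|\le k$.

The square $(-R^3/2,R^3/2)^2$ contains the support of $U$ and all the points $(x_1,|x'|^2)$ with $x\in\mathcal Q$. The Fourier coefficients of $U$ on this square satisfy $|c_{j,l}|\le CR^{16d}$ and, after $k$ integrations by parts,
\[
|c_{j,l}|\le CR^{16d+19k}\max(|j|,|l|)^{-k}.
\]
Hence, uniformly for $x\in\mathcal Q$,
\begin{equation}\label{eq:expansion}
U(x_1,|x'|^2)=\sum_{|j|,|l|\le R^{20}}c_{j,l}\,e\Bigl(\frac{jx_1}{R^3}\Bigr)e\Bigl(\frac{l|x'|^2}{R^3}\Bigr)+O\bigl(R^{16d+40-k}\bigr).
\end{equation}

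\noindent\textit{Step 2: Correction of each chirp.}
Let $1\le\tau\le2R^{18}$, so that $R\le\sqrt\tau X\le R^{11}$. We apply Theorem~\ref{thm:chirp} on the cube $[-\sqrt\tau X,\sqrt\tau X]^m$ and rescale. This gives an exponential sum with at most $R^{m/4}$ terms, bounded by $R^{m/4}$ on $\R^m$, which differs from $e(\tau|x'|^2)$ by at most $R^{-(A+20)d}$ on $[-X,X]^m$, except on a set of measure at most $X^mR^{-cm}\le X^mR^{-37}$.

For $|l|\le R^{20}$ we have $l/R^3=\tau_1-\tau_2$, where $\tau_1=R^{18}+l/R^3$ and $\tau_2=R^{18}$ are both in the above range. Multiplying the sum for $\tau_1$ by the conjugate of the sum for $\tau_2$, we obtain an exponential sum $G_l$ with at most $R^{d/2}$ terms and $\|G_l\|_\infty\le R^{d/2}$, and a set $E_l\subset[-X,X]^m$ with $|E_l|\le2X^mR^{-37}$, such that
\begin{equation}\label{eq:Gl}
\bigl|e(l|x'|^2/R^3)-G_l(x')\bigr|\le3R^{-(A+20)d},\qquad x'\in[-X,X]^m\setminus E_l.
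\end{equation}

\noindent\textit{Step 3: The decomposition.}
We define
\[
G(x)=\sum_{|j|,|l|\le R^{20}}c_{j,l}\,e\Bigl(\frac{jx_1}{R^3}\Bigr)G_l(x'),\qquad
E=\Bigl\{x\in\mathcal Q:\ |x'|<2\ \text{ or }\ x'\in\bigcup_{l}E_l\Bigr\}.
\]
The frequencies of $G$ belong to a set of at most $CR^{40+d/2}$ points that does not depend on $u$. Let $F$ be the union of the balls of radius $1/R$ centered at these points. Since $X^d=R^{d+1}$ and $d\ge100$, for large $R$ we have
\[
|E|\le CX+CR^{20}R^{d+1}R^{-37}\le R^{d-15},\qquad|F|\le CR^{40-d/2}\le1,
\]
and $\|G\|_\infty\le CR^{16d+40+d/2}\le R^{17d}$. Finally, let
\[
u_2=wG,\qquad u_1=(u-u_2)\mathbf 1_E,\qquad u_3=(u-u_2)\mathbf 1_{\R^d\setminus E}.
\]
Then $u_2\in PW_F$, $\|u_2\|_2\le R^{18d}$ and $\|u_1\|_2\le1+R^{18d}$. By \eqref{eq:uU}, \eqref{eq:expansion} and \eqref{eq:Gl},
\[
\|u_3\|_{L^2(\mathcal Q)}\le C|\mathcal Q|^{1/2}R^{16d+40-(A+20)d}\le\tfrac12R^{-Ad}.
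\]
Outside $\mathcal Q$ we have $|u_3|\le R^{17d}|w|$. Since $\hat\varphi$ is a Schwartz function and $X/R=R^{1/d}$, the norm of $w$ in $L^2(\R^d\setminus\mathcal Q)$ decays faster than any power of $R$. This completes the proof.
\end{proof}

\section{Proof of the main results}
\label{sec:proofs}

Throughout this section $d\ge100$ is fixed, $s$ is large, and we define $R$ and $\rho$ by
\[
s=R^{d-5},\qquad\rho=R^{-15}.
\]
Norms without a subscript are $L^2$ norms or operator norms on $L^2$. Let $P_\Omega$ be the multiplication by $\mathbf 1_\Omega$ and let $Q_\Sigma$ be the orthogonal projection onto $PW_\Sigma$. Then
\begin{equation}\label{eq:L}
L(\Omega,\Sigma)=1-\|P_\Omega Q_\Sigma\|^2=\inf\Bigl\{\frac{\|f-g\|^2}{\|f\|^2}:\ f=Q_\Sigma f\ne0,\ g=P_\Omega g\Bigr\},
\end{equation}
with the convention that $L=1$ if one of the sets is null. The leakage decreases when the sets grow. Taking adjoints and complex conjugates, we see that $L(\Omega,\Sigma)=L(\Sigma,\Omega)$. The operator $P_\Omega Q_\Sigma$ is Hilbert--Schmidt, so the infimum is attained.

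We will use the following case of the main theorem of \cite{Jam07}: there is $C=C(d)$ such that
\[
L(\Omega,B_T)\ge C^{-1}\exp\bigl(-CT|\Omega|^{1/d}\bigr)
\]
for every $T>0$ and every set $\Omega$ of finite measure. In particular,
\begin{equation}\label{eq:jaming}
L(\Omega,\Sigma)\ge\exp(-CR^{2-5/d})\qquad\text{if }|\Omega|\le s\text{ and }\Sigma\subset B_{2R}.
\end{equation}

We fix a radial function $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$, $\chi=1$ on $B_1$ and $|\hat\chi(\xi)|\le C\exp(-|\xi|^{1-1/d})$. It can be obtained by convolving $\mathbf 1_{B_{3/2}}$ with a bump function in a Gevrey class of order close to $1$. We denote by $\chi_T$ the multiplication by $\chi(x/T)$, and by $\chi_T(D)$ the Fourier multiplier with symbol $\chi(\xi/T)$. By Young's inequality, for $T\ge R$ and $T'>0$,
\begin{equation}\label{eq:omega}
\|(1-Q_{B_{T'+R}})\,\chi_T\,Q_{B_{T'}}\|=\|(1-P_{B_{T'+R}})\,\chi_T(D)\,P_{B_{T'}}\|\le\omega\coloneqq\int_{|\xi|\ge R^2}|\hat\chi|.
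\end{equation}
Since $\omega\le C\exp(-\frac12R^{2-2/d})$, it follows from \eqref{eq:jaming} that, for large $R$,
\begin{equation}\label{eq:negligible}
\omega+e^{-R^2}\le e^{-R}L(\Omega,\Sigma)^{1/2}\qquad\text{if }|\Omega|\le s\text{ and }\Sigma\subset B_{2R}.
\end{equation}

Before absorbing the leakage we need two technical lemmas. The first one discards the distant parts of the sets.

\begin{lemma}\label{lem:truncation}
If $R$ is large and $\Omega,\Sigma$ are radial sets of measure $s$, then
\[
L(\Omega\cap B_{2R},\Sigma\cap B_{2R})\le400\,L(\Omega,\Sigma).
\]
\end{lemma}

\begin{proof}
On the functions whose angular part is a spherical harmonic of degree $l$, the Fourier transform acts, up to a unimodular constant, as the operator on $L^2((0,\infty),dr)$ with kernel $2\pi\sqrt{rr'}J_{l+d/2-1}(2\pi rr')$; see \cite[Chapter IV, Theorem 3.10]{SW71}. These Bessel functions are bounded by $1$. Estimating the Hilbert--Schmidt norm for each $l$, we find that two radial sets $V,V'$ with sets of radii $I,I'$ satisfy
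\[
\|P_VQ_{V'}\|^2\le4\pi^2\int_Ir\,dr\int_{I'}r\,dr.
\]
For $\Omega_\infty=\Omega\setminus B_R$ and $\Sigma_\infty=\Sigma\setminus B_R$ the corresponding integral is at most $CR^{2-d}s=CR^{-3}$. Hence, if $P=P_{B_{3R}}$, $Q=Q_{B_{3R}}$ and $R$ is large,
\begin{equation}\label{eq:thin}
\|P_{\Omega_\infty}Q_{\Sigma_\infty}\|,\quad\|P_{\Omega_\infty}Q\|,\quad\|PQ_{\Sigma_\infty}\|\le\tfrac18.
\end{equation}

Let $f\in PW_\Sigma$ and $g=P_\Omega f$ satisfy $\|f\|=1$ and $\|f-g\|=\eps\coloneqq L(\Omega,\Sigma)^{1/2}$. We set
\[
a=(1-\chi_R)g=P_{\Omega_\infty}a,\qquad b=(1-\chi_R(D))f=Q_{\Sigma_\infty}b.
\]
Since $g=(g-f)+\chi_R(D)f+b$, we have
\[
a=P_{\Omega_\infty}Qa+P_{\Omega_\infty}(1-Q)(1-\chi_R)\bigl[(g-f)+\chi_R(D)f+b\bigr].
\]
The first term has norm at most $\frac18\|a\|$. The contribution of $g-f$ is at most $\eps$, and that of $\chi_R(D)f$ is at most $\omega$ by \eqref{eq:omega}. Writing $(1-Q)(1-\chi_R)=1-\chi_RP-Q(1-\chi_R)$ and using \eqref{eq:thin}, we see that the contribution of $b$ is at most $\frac38\|b\|$. Therefore
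\[
\|a\|\le\tfrac18\|a\|+\tfrac38\|b\|+\eps+\omega.
\]
Exchanging space and frequency gives the same inequality with $a$ and $b$ interchanged. Adding the two, we get $\|a\|+\|b\|\le4(\eps+\omega)$.

Let $L_0=L(\Omega\cap B_{2R},\Sigma\cap B_{2R})$. If $\eps+\omega\le\frac1{10}$, we test \eqref{eq:L} with $f-b$ and $g-a$, and we obtain $L_0^{1/2}\le10(\eps+\omega)$. Otherwise this inequality is trivial. By \eqref{eq:negligible}, $10\,\omega\le\frac12L_0^{1/2}$, and so $L_0^{1/2}\le20\eps$.
\end{proof}

The second lemma frees some measure, at a polynomial cost in the leakage.

\begin{lemma}\label{lem:trimming}
Let $R$ be large and let $\Omega,\Sigma\subset B_{2R}$ be radial sets of measure at most $s$. Then there is a radial set $\Omega_1\subset B_{2R}$ such that
\[
|\Omega_1+B_\rho|\le s-R^{d-13},\qquad|(\Omega_1+B_\rho)\setminus\Omega|\le CR^{d-14},\qquad L(\Omega_1,\Sigma)\le CR^dL(\Omega,\Sigma).
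\]
\end{lemma}

\begin{proof}
Let $\ell=L(\Omega,\Sigma)$. If $\ell=1$ we take $\Omega_1=\emptyset$. Otherwise, let $f\in PW_\Sigma$ satisfy $\|f\|=1$ and $\int_{\R^d\setminus\Omega}|f|^2=\ell$.

\noindent\textit{Step 1: Reduction to a polynomial.}
Let $n=\lceil400R^2\rceil$ and let $f_n$ be the Taylor polynomial of $f$ at the origin of degree $n-1$. By Fourier inversion, on $B_{4R}$ we have
\[
|f-f_n|\le\|\hat f\|_1\frac{(16\pi R^2)^n}{n!}\le CR^{d/2}e^{-n}\le e^{-R^2}.
\]
By \eqref{eq:negligible}, the integral of $|f-f_n|^2$ over $B_{4R}$ is at most $\ell$. The function
\[
q(r)=\int_{\mathbb S^{d-1}}|f_n(r\vartheta)|^2\,d\vartheta
\]
is a nonnegative polynomial of degree less than $2n$. If $I\subset[0,2R]$ is the set of radii of $\Omega$, then
\begin{equation}\label{eq:q}
\int_{[0,4R]\setminus I}q(r)r^{d-1}\,dr\le4\ell.
\end{equation}
By Markov's inequality for the derivative of a polynomial, $q$ exceeds half of its maximum on $[2R,4R]$ on a subinterval of length at least $R/(8n^2)$. Hence
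\[
\max_{[2R,4R]}q\le Cn^2R^{-1}\int_{2R}^{4R}q\le CR^{4-d}\ell\le\ell.
\]
The set $J=\{r\in[0,2R]:q(r)>\ell\}$ is a union of at most $2n$ intervals. By \eqref{eq:q}, the radial set $\widetilde\Omega=\{x:|x|\in J\}$ satisfies $|\widetilde\Omega\setminus\Omega|\le C$.

\noindent\textit{Step 2: Removal of the outer shells.}
Let $r_0$ be the smallest number in $[0,2R]$ such that $|J\cap[r_0,2R]|\le R^{-6}$, and let $\Omega_1=\widetilde\Omega\cap B_{r_0}$.

Suppose that $q\le M$ on $[b,4R]$, with $b\le2R$. By the extremal property of the Chebyshev polynomial $T_{2n}$,
\[
q\le M\,T_{2n}(1+t/R)\le M\exp\bigl(2n\sqrt{2t/R}\bigr)\qquad\text{on }[b-t,b].
\]
We apply this to the components of $J\cap[r_0,2R]$ from right to left, recalling that $q\le\ell$ between them. Their lengths $t_i$ satisfy $\sum\sqrt{t_i}\le\sqrt{2nR^{-6}}$, so
\[
q\le\ell\exp\bigl(4n^{3/2}R^{-7/2}\bigr)\le2\ell\qquad\text{on }[r_0,4R].
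\]
Thus $q(|x|)\le2\ell$ for all $x\in B_{2R}\setminus\Omega_1$, and
\[
L(\Omega_1,\Sigma)\le\int_{\R^d\setminus\Omega_1}|f|^2\le3\ell+2\int_{B_{2R}\setminus\Omega_1}|f_n|^2\le CR^d\ell.
\]

\noindent\textit{Step 3: Estimate of the measure.}
If $|B_{r_0}|\le s/2$, then $|\Omega_1|\le s/2$. Otherwise $r_0^{d-1}\ge s/(CR)$ and $|J\cap[r_0,2R]|=R^{-6}$, so that
\[
|\Omega_1|\le s+C-C^{-1}sR^{-7}=s+C-C^{-1}R^{d-12}.
\]
In both cases $|\Omega_1|\le s-2R^{d-13}$. Since $\Omega_1$ consists of at most $2n$ shells,
\[
|(\Omega_1+B_\rho)\setminus\Omega_1|\le CnR^{d-1}\rho\le CR^{d-14},
\]
and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take $d_0$, $k_0$, $E$ and $F$ from Proposition~\ref{prop:axial}, applied with $A_1=A+2$ in place of $A$.

\noindent\textit{Step 1: The new sets.}
We apply Lemma~\ref{lem:truncation}, and then Lemma~\ref{lem:trimming} twice, the second time with the roles of the two sets exchanged. We obtain radial sets $\Omega_1,\Sigma_1\subset B_{2R}$ with
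\begin{equation}\label{eq:eps}
\eps^2\coloneqq L(\Omega_1,\Sigma_1)\le CR^{2d}L(\Omega,\Sigma).
\end{equation}
Let $H=E\cup F\cup(-F)\cup B_{\sqrt R}$, so that $|H|\le CR^{d-15}$. The sets $(\Omega_1+B_\rho)\cup H$ and $(\Sigma_1+B_\rho)\cup H$ have measure less than $s$. We complete them, with a subset of $\Omega$ and a subset of $\Sigma$ respectively, to sets $\Omega'$ and $\Sigma'$ of measure $s$. Then
\[
|\Omega'\triangle\Omega|+|\Sigma'\triangle\Sigma|=2|\Omega'\setminus\Omega|+2|\Sigma'\setminus\Sigma|\le CR^{d-14}\le s^{1-1/d}.
\]
In view of \eqref{eq:eps}, and since $s\le R^d$, it is enough to prove that
\begin{equation}\label{eq:goal}
L(\Omega',\Sigma')\le CR^{-2A_1d}\eps^2.
\end{equation}
Both sets contain $B_{\sqrt R}$. Testing \eqref{eq:L} with the truncations of $e^{-\pi|x|^2}$ to this ball in frequency and in space, we get $L(\Omega',\Sigma')\le Ce^{-R}$. This proves \eqref{eq:goal} if $\eps^2>e^{-R/2}$. From now on we assume that $\eps^2\le e^{-R/2}$.

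\noindent\textit{Step 2: An axial extremal function.}
The top eigenspace of $Q_{\Sigma_1}P_{\Omega_1}Q_{\Sigma_1}$ consists of continuous functions and is invariant under the orthogonal group. Hence it contains a function that is nonzero at some point of the $x_1$-axis. Averaging this function over the orthogonal maps that fix the axis pointwise does not change its value at that point. After normalizing, we obtain an axial $f\in PW_{\Sigma_1}$ such that
\[
\|f\|=1,\qquad\|f-g\|=\eps,\qquad\text{where }g=P_{\Omega_1}f.
\]

\noindent\textit{Step 3: Smoothing and splitting of the error.}
Let $\varphi_\rho=\rho^{-d}\varphi(\cdot/\rho)$ and consider the contraction
\[
Wh(x)=\hat\varphi(\rho x)\,(\varphi_\rho*h)(x).
\]
Then $Wf\in PW_{\Sigma_1+B_\rho}$, and $Wg$ vanishes outside $\Omega_1+B_\rho$. Since $|1-\hat\varphi(\rho\,\cdot)|\le C\rho R$ on $B_{2R}$, we have $\|Wf-f\|\le C\rho R+2\eps$, and therefore $\|Wf\|\ge\frac12$. The normalized error
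\[
h=\eps^{-1}W(f-g)
\]
is axial and satisfies $\|h\|\le1$ and $\|\partial^\gamma h\|+\|x^\gamma h\|\le C_\gamma R^{15|\gamma|}$ for every $\gamma$. We set
\[
u=\chi_{3R}h,\qquad v=\chi_{4R}(D)(1-\chi_{3R})h.
\]
Notice that $(1-\chi_{3R})Wg=0$ and $Wf\in PW_{B_{3R}}$. Hence
\[
h-u-v=-\eps^{-1}\bigl(1-\chi_{4R}(D)\bigr)\chi_{3R}Wf,
\]
and by \eqref{eq:omega} and \eqref{eq:negligible},
\begin{equation}\label{eq:corner}
\|h-u-v\|\le\omega/\eps\le e^{-R}.
\end{equation}

\noindent\textit{Step 4: Absorption of the error.}
Both $u$ and $\hat v$ are smooth and axial, vanish outside $B_{8R}$, and satisfy \eqref{eq:sobolev} if $R$ is large. We apply Proposition~\ref{prop:axial} to each of them, and we invert the Fourier transform in the second decomposition. This gives $u=u_1+u_2+u_3$ and $v=v_1+v_2+v_3$, where
\[
u_1=P_Eu_1,\qquad u_2\in PW_F,\qquad v_1\in PW_E,\qquad v_2=P_{-F}v_2.
\]
These four functions have norm at most $R^{19d}$, while $\|u_3\|,\|v_3\|\le R^{-A_1d}$. We define
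\[
f'=Wf-\eps(u_2+v_1),\qquad g'=Wg+\eps(u_1+v_2).
\]
Then $f'\in PW_{\Sigma'}$, and $g'$ vanishes outside $\Omega'$. Moreover,
\[
\|f'\|\ge\tfrac12-2e^{-R/4}R^{19d}\ge\tfrac14
\]
and, by \eqref{eq:corner},
\[
\|f'-g'\|=\eps\,\|(h-u-v)+u_3+v_3\|\le3R^{-A_1d}\eps.
\]
Testing \eqref{eq:L} with $f'$ and $g'$, we arrive at \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:UP}]
Two nonzero orthogonal projections satisfy $\|P+Q\|=1+\|PQ\|$. Hence
\[
K(\Omega,\Sigma)^{-1}=2-\|P_\Omega+Q_\Sigma\|=1-\|P_\Omega Q_\Sigma\|,
\]
which lies between $\frac12L(\Omega,\Sigma)$ and $L(\Omega,\Sigma)$. It remains to apply Theorem~\ref{thm:main} with $\Omega=\Sigma=B$.
\end{proof}

\section{Final remarks}
\label{sec:remarks}

The threshold $d_0$ is effective but very large, since it is of the order of $1/c$, with $c$ as in Theorem~\ref{thm:chirp}. Our argument gives no information about \eqref{eq:FK} in low dimensions, and in particular on the line.

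Both sets are modified in Theorem~\ref{thm:main}. Thus it does not decide the problem in which $\Sigma$ is a fixed ball and only $\Omega$ varies.

Finally, the gain in Theorem~\ref{thm:main} is a power of $s$, whereas the leakage of two balls is exponentially small in $s^{2/d}$. The order of magnitude $\exp(-C(|\Omega||\Sigma|)^{1/d})$ predicted in \cite{Jam07} is therefore neither proved nor disproved here. What follows from our result is that, in high dimensions, it cannot be obtained by comparing the two sets with radial sets of the same measures, even at the cost of a constant factor.

\end{document}
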